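\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\kk}{\Bbbk}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\minus}{\smallsetminus}
\DeclareMathOperator{\link}{link}

\begin{document}

\title[Cohen--Macaulay complexes of superlinear diameter]
{Cohen--Macaulay complexes of superlinear diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dual graph of a Cohen--Macaulay simplicial complex can be read from the first differential in the linear irreducible resolution of its face ring. By gluing many layers, whose resolutions can be spliced, we construct Cohen--Macaulay complexes on $n$ vertices whose dual graphs have diameter at least $(\frac1{36}-o(1))\,n\log_2 n$. The complexes are shellable. Hence no linear Hirsch bound holds for either class. If the Cohen--Macaulay property is relaxed to Serre's condition $(S_r)$, for any fixed $r\geq2$, then the diameter can have order $n^2/\log n$. For $r=2$ this gives normal complexes attaining the order of growth found by Eisenbrand, H\"ahnle, Razborov and Rothvo\ss\ for connected layer families.

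\smallskip\noindent
{\it 2020 AMS Classification:} 05E45, 13F55, 52B05 (primary) 13C14, 52B22 (secondary)
\end{abstract}

\maketitle

\section{Introduction}

Let $\Delta$ be a pure simplicial complex with $n$ vertices, whose facets have $d$ vertices each. Its \textbf{dual graph} has a node for every facet, two facets being adjacent when they share $d-1$ vertices. The \textbf{diameter} of $\Delta$ is the diameter of this graph. For the boundary of a simplicial polytope, the Hirsch conjecture predicted diameter at most $n-d$. That bound fails for spheres \cite{MW} and for polytopes \cite{San12,MSW}, but the counterexamples exceed it only by a constant factor. The \emph{linear} Hirsch problem asks whether the diameter is $O(n)$. It can be posed for each class in the chain
\[
 \text{polytopal}\ \Rightarrow\ \text{shellable}\ \Rightarrow\
 \text{Cohen--Macaulay}\ \Rightarrow\ (S_r)\ \Rightarrow\ \text{normal},
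\]
where $r\geq 2$, and \textbf{normal} means that all links of positive dimension are connected.

We answer it negatively for every class but the first, in three steps.
\begin{itemize}
\item Glue layers along a \textbf{track}, which is a sequence of complexes sharing no facets.
\item Build Cohen--Macaulay tracks of length about $n\log n$ by splitting and merging the parts of a partition.
\item Trade the Cohen--Macaulay property for $(S_r)$, to reach almost quadratic diameter.
\end{itemize}
The main results are Theorem~\ref{t:main}, which gives shellable complexes of diameter $\Omega(n\log n)$, and Theorem~\ref{t:serre}, which gives $(S_r)$ complexes of diameter $\Omega(n^2/\log n)$.

The general upper bounds for polytopes, due to Larman \cite{Lar} and to Kalai and Kleitman \cite{KK}, hold for all normal complexes; see the survey \cite{San13}. The Hirsch bound itself holds for vertex decomposable complexes \cite{PB} and for normal flag complexes \cite{AB}. The algebraic form of the problem is studied in \cite{BV,Hol}. All lower bounds known to us for normal complexes, including those in \cite{Hol}, are linear in $n$. Larger diameters were known once normality is dropped \cite{CS}, and in abstractions where adjacency is not determined by shared vertices \cite{EHRR,BK}. The closest work is that of Eisenbrand, H\"ahnle, Razborov and Rothvo\ss\ \cite{EHRR}, who construct \emph{connected layer families} of length $\Omega(n^2/\log n)$. Our tracks are their layer families, and Lemma~\ref{l:ehrr} is a version of their construction. The length of a layer family need not bound distances in the dual graph of its union, however, because far apart layers can share faces with $d-1$ vertices.

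To check the Cohen--Macaulay property we use Miller's theorem \cite{Mil} that a face ring is Cohen--Macaulay exactly when it has a linear irreducible resolution. Suppose a sequence of Cohen--Macaulay complexes has Cohen--Macaulay consecutive intersections of codimension one, and no face returns after it has disappeared. Then the linear resolutions splice to a linear resolution for the union (Proposition~\ref{p:splice}). Running two tracks alternately, one in each factor of a join, removes all shortcuts (Proposition~\ref{p:stagger}). It remains to make a track long. We keep a partition of the vertices, and repeatedly split one part in two while merging two others. If the four pieces have size $s$, then their transversals are faces that occur at no other time, and there are enough of them for $s/4$ layers. Each vertex takes part in such moves at about $\log n$ different scales, and this produces the logarithm.

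\subsection*{Notation}
Fix an arbitrary field $\kk$. Homology is reduced, with coefficients in $\kk$. The face ring of a complex $K$ is $\kk[K]$, and $\kk[F]$ is the polynomial ring on a face $F$; both are viewed as $\ZZ^n$-graded modules over the polynomial ring on all vertices. A pure complex has \textbf{rank} $d$ if its facets have $d$ vertices. For families $\cC,\cC'$ of sets on disjoint ground sets, put
\[
 \cC*\cC'=\{\sigma\cup\sigma' \mid \sigma\in\cC,\ \sigma'\in\cC'\}.
\]
For a nonempty set $V$, write $\langle V\rangle$ for the complex of subsets of $V$ with at most one element. A \textbf{partial transversal} of a collection of disjoint sets is a subset of their union that meets each at most once; it is a \textbf{transversal} if it meets them all. Intervals of integers may be empty. We use the standard facts about face rings in \cite[Chapter~5]{BH}, in particular that shellable complexes are Cohen--Macaulay.

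\section{Spliced resolutions}

A \textbf{linear irreducible resolution} of the face ring of a complex $K$ of rank $d$ is an exact sequence of $\ZZ^n$-graded modules
\[
 0\to\kk[K]\to W^0\to W^1\to\cdots
\]
in which $W^i$ is a finite direct sum of modules $\kk[F]$ with $|F|=d-i$. We need the following two facts.

\begin{thm}[{Miller \cite[Theorems~2.4 and~4.2]{Mil}}]\label{t:miller}
The complex $K$ is Cohen--Macaulay over $\kk$ if and only if $\kk[K]$ has a linear irreducible resolution. Every irreducible resolution is the $\NN^n$-graded part of a $\ZZ^n$-graded injective resolution.
\end{thm}

In the minimal such resolution, $W^0$ has one summand for each facet. Two facets are adjacent precisely when both map nontrivially to the copies of one and the same $\kk[F]$ in $W^1$. The linear resolutions below are assembled from a long chain of pieces.

\begin{defn}
A sequence $L_1,\ldots,L_T$ of simplicial complexes is \textbf{convex} if $\{t\mid\sigma\in L_t\}$ is an interval for every set $\sigma$.
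\end{defn}

\begin{prop}\label{p:splice}
Let $L_1,\ldots,L_T$ be convex, with union $\Delta$. If each $L_t$ is Cohen--Macaulay of rank $d$ and each $L_t\cap L_{t+1}$ is Cohen--Macaulay of rank $d-1$, then $\Delta$ is Cohen--Macaulay.
\end{prop}
\begin{proof}
Restrictions and their consecutive differences give a sequence
\begin{equation}\label{eq:mv}
 0\to\kk[\Delta]\to\bigoplus_t\kk[L_t]
 \stackrel{\varphi}{\to}\bigoplus_t\kk[L_t\cap L_{t+1}]\to0 .
\end{equation}
In a degree whose support $\sigma$ is a face of $\Delta$, this is the augmented cochain complex of the path with nodes $\{t\mid\sigma\in L_t\}$. In all other degrees it is zero. So it is exact.

Let $U^\bullet$ and $W^\bullet$ be direct sums of linear irreducible resolutions for the summands of the source and target of $\varphi$. By Theorem~\ref{t:miller}, $\varphi$ lifts to a map $U^\bullet\to W^\bullet$: lift it to injective resolutions and take $\NN^n$-graded parts. Since $\varphi$ is onto, the shifted mapping cone, with terms $U^i\oplus W^{i-1}$, resolves $\kk[\Delta]$. The summands of both $U^i$ and $W^{i-1}$ have the form $\kk[F]$ with $|F|=d-i$. The resolution is therefore linear, and Theorem~\ref{t:miller} applies.
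\end{proof}

When the resolutions are only partly linear, we use the same splicing one link at a time. Set
\[
 \delta_K(\sigma)=\min\{j\mid\widetilde H_{j-1}(\link_K\sigma)\neq0\},
\]
with value $\infty$ if there is no such $j$ or if $\sigma\notin K$.

\begin{lemma}\label{l:local}
If $L_1,\ldots,L_T$ is convex with union $\Delta$, then $\delta_\Delta(\sigma)$ is at least the minimum of the numbers $\delta_{L_t}(\sigma)$ and $\delta_{L_t\cap L_{t+1}}(\sigma)+1$.
\end{lemma}
\begin{proof}
The links of $\sigma$ form a convex sequence. The argument for \eqref{eq:mv} gives an exact sequence of augmented chain complexes
\[
 0\to\bigoplus_t\widetilde C(\link_{L_t\cap L_{t+1}}\sigma)
 \to\bigoplus_t\widetilde C(\link_{L_t}\sigma)
 \to\widetilde C(\link_\Delta\sigma)\to0 .
\]
Take the long exact sequence in homology.
\end{proof}

To record shellability along the way, it helps to allow families that are not closed under taking subsets.

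\begin{defn}
A family $\cC$ of sets is \textbf{$d$-shellable} if it is a disjoint union of Boolean intervals $[R_1,F_1],\ldots,[R_m,F_m]$ with all $|F_i|=d$, such that no member of an interval is contained in a member of an earlier interval.
\end{defn}

For a simplicial complex this is ordinary shellability of rank $d$. Any family of $d$-element sets is $d$-shellable, and $\langle V\rangle$ is $1$-shellable.

\begin{lemma}\label{l:shell}
Let $\cC$ be $d$-shellable and $\cC'$ be $d'$-shellable.
\begin{enumerate}
\item If $d=d'$ and no member of $\cC'$ is contained in a member of $\cC$, then $\cC\cup\cC'$ is $d$-shellable.
\item If the ground sets are disjoint, then $\cC*\cC'$ is $(d+d')$-shellable.
\end{enumerate}
\end{lemma}
\begin{proof}
For part~1, list the intervals of $\cC$ before those of $\cC'$. For part~2, list the products of intervals lexicographically.
\end{proof}

\section{Tracks and sum complexes}

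This section reduces the diameter problem to the construction of long tracks, and supplies the complexes from which they will be made.

\begin{defn}
A \textbf{track} of rank $\ell$ and length $T$ is a convex sequence $K_1,\ldots,K_T$ of pure complexes of rank $\ell$, called \textbf{layers}, no two of which share a facet. The track is
\begin{itemize}
\item \textbf{Cohen--Macaulay} if every $K_t$ is Cohen--Macaulay and every $K_t\cap K_{t+1}$ is Cohen--Macaulay of rank $\ell-1$;
\item \textbf{shellable} if every $K_t$ and every $K_{t+1}\minus K_t$ is $\ell$-shellable.
\end{itemize}
\end{defn}

\begin{prop}\label{p:stagger}
Let $K_1,\ldots,K_T$ be a Cohen--Macaulay track of rank $\ell$, and let $K'_1,\ldots,K'_T$ be a copy of it on disjoint vertices. Then
\[
 \Delta=\bigcup_{t'\leq t\leq t'+1}K_t*K'_{t'}
\]
is Cohen--Macaulay of rank $2\ell$ and has diameter at least $2T-2$. If the track is shellable, then so is $\Delta$.
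\end{prop}
\begin{proof}
Put $L_{2t-1}=K_t*K'_t$ and $L_{2t}=K_{t+1}*K'_t$. Both indices are nondecreasing along $L_1,\ldots,L_{2T-1}$, so this sequence is convex. Its consecutive intersections are
\[
 (K_t\cap K_{t+1})*K'_t\quad\text{and}\quad K_{t+1}*(K'_t\cap K'_{t+1}).
\]
Joins of Cohen--Macaulay complexes are Cohen--Macaulay, so Proposition~\ref{p:splice} applies.

A facet of $\Delta$ has the form $F\cup F'$, where $F$ is a facet of a unique $K_t$ and $F'$ is a facet of a unique $K'_{t'}$, and then $t-t'\in\{0,1\}$. An adjacent facet retains either all of $F$ or all of $F'$. So it has the same $t$ or the same $t'$, and the other index changes by at most $1$. Hence $t+t'$ changes by at most $1$ along each edge of the dual graph. It takes the values $2$ and $2T$, which proves the bound on the diameter.

By convexity, the faces of $L_{u+1}$ that lie in no earlier $L_{u'}$ are those of $L_{u+1}\minus L_u$. This family is $(K_{t+1}\minus K_t)*K'_t$ or $K_{t+1}*(K'_{t+1}\minus K'_t)$. The last assertion now follows from Lemma~\ref{l:shell}.
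\end{proof}

Let $V_1,\ldots,V_k$ be disjoint copies of $\ZZ/s\ZZ$, where $s\geq k$. For $I\subseteq\ZZ/s\ZZ$, let $X_k(I)$ be the complex consisting of
\begin{itemize}
\item all partial transversals that miss some $V_i$, and
\item all transversals whose elements have their sum in $I$.
\end{itemize}
These are the multipartite analogues \cite{Mes} of the sum complexes of Linial, Meshulam and Rosenthal \cite{LMR}.

\begin{lemma}\label{l:sum}
If $I$ contains $k$ consecutive residues, then $X_k(I)$ is $k$-shellable.
\end{lemma}
\begin{proof}
The case $k=1$ is clear, so let $k\geq2$ and use induction. Write the vertices in $V_k$ as $x=0,\ldots,s-1$. The link of $x$ is $X_{k-1}(I-x)$, and $X_k(I)$ is the union of the cones $\langle\{x\}\rangle*X_{k-1}(I-x)$. Add these cones in order. The first is $k$-shellable by induction.

For $x\geq1$, let $U=\bigcup_{x'<x}(I-x')$. The faces added with the cone at $x$ are
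\begin{enumerate}
\item[(a)] the members of $\{\{x\}\}*X_{k-1}\bigl((I-x)\cap U\bigr)$, and
\item[(b)] the members of the intervals $[F,F\cup\{x\}]$, where $F$ is a transversal of $V_1,\ldots,V_{k-1}$ with sum in $(I-x)\minus U$.
\end{enumerate}
The set $(I-x)\cap U$ contains $(I-x)\cap(I-x+1)$, so it contains $k-1$ consecutive residues. The family (a) is therefore $k$-shellable. No set $F$ in (b) is contained in a member of (a), or in a member of another interval in (b). Apply Lemma~\ref{l:shell}.
\end{proof}

\section{Construction of long Cohen--Macaulay complexes}

A partition of a set \textbf{separates} two elements if they lie in different parts.

\begin{defn}
Let $s$ be a positive multiple of $4$. A \textbf{move of size $s$} changes a partition by replacing three of its parts
\[
 V_1,\quad V_2,\quad V_3\cup V_4\qquad\text{with}\qquad
 V_1\cup V_2,\quad V_3,\quad V_4,
\]
where $V_1,\ldots,V_4$ are disjoint sets of cardinality $s$. A \textbf{schedule} on a finite set $V$ is a sequence $P_0,\ldots,P_m$ of partitions of $V$, each obtained from its predecessor by a move, such that
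\begin{equation}\label{eq:sep}
 \{p\mid P_p\text{ separates }v\text{ and }w\}\text{ is an interval for all }v,w\in V.
\end{equation}
\end{defn}

Moves preserve the number of parts.

\begin{prop}\label{p:track}
Suppose a schedule on $V$ has $h$ parts and $m\geq1$ moves, of sizes $s_1,\ldots,s_m$. Then there is a track of rank $h+1$ and length $m+\frac14\sum_p s_p$, on $|V|+m$ vertices, that is both Cohen--Macaulay and shellable.
\end{prop}
\begin{proof}
Let $\Pi_p$ be the complex of partial transversals of $P_p$. It is a join of $h$ complexes of the form $\langle V'\rangle$, so it is $h$-shellable. A set lies in $\Pi_p$ when all its pairs are separated by $P_p$. Hence $\Pi_0,\ldots,\Pi_m$ is convex, by \eqref{eq:sep}.

\emph{The layers.} Consider the move from $P_{p-1}$ to $P_p$, with its four sets $V_1,\ldots,V_4$ of size $s=s_p$. Identify each of them with $\ZZ/s\ZZ$. Let $\Gamma$ be the complex of partial transversals of the $h-3$ parts not involved in the move, and put
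\[
 \Theta_p=X_4(\varnothing)*\Gamma=\Pi_{p-1}\cup\Pi_p .
\]
The second equality holds because a face of $X_4(\varnothing)*\Gamma$ lies in $\Pi_{p-1}$ when it misses $V_3$ or $V_4$, and in $\Pi_p$ when it misses $V_1$ or $V_2$. The family
\[
 \Theta_p\minus\Pi_{p-1}
 =\bigl\{\{v,w\}\mid v\in V_3,\ w\in V_4\bigr\}*\langle V_1\cup V_2\rangle*\Gamma
\]
is $h$-shellable, and therefore so is $\Theta_p$.

Take a new vertex $c_p$, and divide $\ZZ/s\ZZ$ into sets $I_1,\ldots,I_{s/4}$ of four consecutive residues. \textbf{Stage $p$} consists of the layers
\[
 \langle\{c_p\}\rangle*\Theta_p,\quad X_4(I_1)*\Gamma,\quad\ldots,\quad X_4(I_{s/4})*\Gamma .
\]
All are $(h+1)$-shellable, by Lemmas~\ref{l:shell} and~\ref{l:sum}, and all contain $\Theta_p$. List the stages in the order $p=1,\ldots,m$. The length and the number of vertices are as claimed.

\emph{They form a track.} Call a face of a layer in stage $p$ \textbf{$p$-full} if it meets each of $V_1,\ldots,V_4$. Within stage $p$, such a face $\sigma$ lies in only one layer, which is determined by the sum of those four vertices. Suppose $\sigma$ also lies in a layer of stage $p'$. Then every pair in $\sigma$ is separated by $P_{p'-1}$ or by $P_{p'}$. The vertices of $\sigma$ in $V_3$ and $V_4$ are separated by $P_p$ but not by $P_{p-1}$, hence by no earlier partition. This forces $p'\geq p$. The vertices of $\sigma$ in $V_1$ and $V_2$ are separated by $P_{p-1}$ but not by $P_p$, hence by no later partition. This forces $p'\leq p$.

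So a $p$-full face lies in just one layer of the whole sequence, and the same is plainly true of a face containing $c_p$. Every facet of a layer is of one of these two kinds, so no facet is shared. Any other set lies either in all layers of stage $p$ or in none, according to whether it lies in $\Pi_{p-1}\cup\Pi_p$. The stages in which it occurs are consecutive because the $\Pi_p$ form a convex sequence. Hence the layers form a track.

\emph{Consecutive layers.} Within stage $p$, consecutive layers meet in $\Theta_p$. The last layer of stage $p-1$ meets the first layer of stage $p$ in
\[
 \Theta_{p-1}\cap\Theta_p=\Pi_{p-1}\cup(\Pi_{p-2}\cap\Pi_p)=\Pi_{p-1}.
\]
Both intersections are shellable of rank $h$, so the track is Cohen--Macaulay.

The faces of $X_4(I_i)*\Gamma$ that are not in the preceding layer form the join of $\Gamma$ with a family of $4$-element sets. This family is $(h+1)$-shellable. For $p\geq2$, the faces of $\langle\{c_p\}\rangle*\Theta_p$ that are not in the preceding layer form the two families
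\[
 \{\{c_p\}\}*\Pi_{p-1}\qquad\text{and}\qquad
 \langle\{c_p\}\rangle*(\Theta_p\minus\Pi_{p-1}).
\]
Both are $(h+1)$-shellable, and no member of the second is contained in a member of the first. So the track is shellable, by Lemma~\ref{l:shell}.
\end{proof}

Condition \eqref{eq:sep} allows a set of vertices to be split repeatedly and then merged repeatedly. Splitting passes from large parts to small ones, and merging goes the other way, yet a move must pair a split with a merge of the same size. The next lemma arranges this by giving each block a different partner at each scale.

\begin{lemma}\label{l:schedule}
For all integers $J,q\geq1$ there is a schedule on $8qJ2^J$ elements, with $2^{J+1}+J-2$ parts and $J(2^J-1)$ moves, in which the sizes of the moves sum to $2qJ^22^J$.
\end{lemma}
\begin{proof}
Take disjoint blocks $B_1,\ldots,B_{2J}$, each of size $q2^{J+2}$. In each block fix nested partitions of \textbf{levels} $0,\ldots,J$ by repeated halving. Level $j$ has $2^j$ parts, each of size $q2^{J+2-j}$, which is a multiple of $4$.

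If one block is at level $j-1$ and another is at level $j$, then they can \textbf{exchange} levels in $2^{j-1}$ moves. Each move halves one part of level $j-1$ in the first block and reunites two halves in the second. The sizes of these moves sum to $q2^{J+1}$, whatever the value of $j$.

Start with $B_j$ at level $j$ for $1\leq j\leq J$, and with the other $J$ blocks at level $0$. This partition has $2^{J+1}+J-2$ parts. Now carry out rounds $i=1,\ldots,J$. At the start of round $i$, the block $B_{i+j-1}$ is at level $j$ for $1\leq j\leq J$, and $B_{J+i}$ is at level $0$. During the round, $B_{J+i}$ exchanges levels with $B_i,B_{i+1},\ldots,B_{i+J-1}$, in that order. It rises to level $J$ and each of its partners drops by one level, so the next round can begin.

Each round has $J$ exchanges and $2^J-1$ moves, which gives the stated totals. Elements of different blocks are always separated. The partition of any one block is never refined after it has been coarsened. Hence \eqref{eq:sep} holds.
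\end{proof}

\begin{thm}\label{t:main}
For all integers $J,q\geq1$ there is a shellable simplicial complex of rank $d=2^{J+2}+2J-2$, with at most $18qJ2^J$ vertices, whose diameter is at least $qJ^22^J$. It is Cohen--Macaulay over every field.
\end{thm}
\begin{proof}
Apply Proposition~\ref{p:track} to the schedule in Lemma~\ref{l:schedule}. The resulting track has rank $2^{J+1}+J-1$, at most $9qJ2^J$ vertices, and length $T\geq qJ^22^{J-1}+1$. Neither it nor the complex in Proposition~\ref{p:stagger} depends on $\kk$. That complex has twice the rank, twice as many vertices, and diameter at least $2T-2$.
\end{proof}

\begin{cor}\label{c:main}
There are shellable complexes on $n$ vertices with diameter at least $(\frac1{36}-o(1))\,n\log_2n$. In particular, the diameter of shellable or Cohen--Macaulay complexes has no linear bound in terms of the number of vertices.
\end{cor}
\begin{proof}
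Take $q=1$ and the largest $J$ with $18J2^J\leq n$. Then $n<36(J+1)2^J$ and $J=(1-o(1))\log_2n$. The diameter in Theorem~\ref{t:main} exceeds $nJ^2/(36(J+1))$. Add cone points until there are $n$ vertices; this preserves shellability and the dual graph.
\end{proof}

\begin{remark}
Keeping $J$ fixed and letting $q$ grow gives arbitrarily large complexes of one rank $d\leq2^{J+3}$, in which the ratio of the diameter to the number of vertices is at least $(\log_2d-3)/18$. So the constant in any bound that is linear for fixed rank, such as Larman's, must tend to infinity with the rank.
\end{remark}

\section{Serre's conditions}

Let $r\geq2$. The face ring of a pure complex $\Delta$ of rank $d$ satisfies Serre's condition $(S_r)$ if and only if
\begin{equation}\label{eq:serre}
 \delta_\Delta(\sigma)\geq\min(r,\,d-|\sigma|)\quad\text{for all }\sigma\in\Delta;
\end{equation}
see \cite{MT}. For $r=2$ this is normality. By Hochster's formula, the depth of $\kk[\Delta]$ is the minimum of $|\sigma|+\delta_\Delta(\sigma)$ over all faces $\sigma$.

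For this weaker goal the layers of a track need not be Cohen--Macaulay, and they can be far more numerous. The following track comes from the method of disjoint coverings in \cite{EHRR}.

\begin{lemma}\label{l:ehrr}
Let $\ell\geq2$ and $N\geq\max(2\ell,27)$, and put $R=\lfloor N/(8\ln N)\rfloor$. There is a track $K_1,\ldots,K_T$ of rank $\ell$ and length $T=(\ell-1)R$, on $2N$ vertices, such that
\begin{enumerate}
\item the faces of $K_t$ with at most $\ell-1$ vertices form a Cohen--Macaulay complex, and
\item $K_t\cap K_{t+1}$ is Cohen--Macaulay of rank $\ell-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $A$ and $B$ be disjoint sets of size $N$. For $1\leq a\leq\ell-1$, let $M_a$ be the complex of sets with at most $a$ elements in $A$ and at most $\ell-a$ elements in $B$. Color its facets independently and uniformly with $R\geq1$ colors. A face with $\ell-1$ vertices lies in at least $N/2$ and at most $N$ facets. The probability that some color is absent from these facets is at most $Re^{-N/2R}\leq N^{-3}$. This event is mutually independent of all such events but those for the fewer than $N\ell$ other faces lying in a common facet with it. Since $eN^{-3}N\ell<1$, the Lov\'asz local lemma \cite[Chapter~5]{AS} gives a coloring in which every face with $\ell-1$ vertices lies in a facet of every color.

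Each color class generates a complex that contains all faces of $M_a$ with at most $\ell-1$ vertices. List these $R$ complexes for $a=1$, then for $a=2$, and so on. A set of size $\ell$ lies in at most one of them. A smaller set, with $i$ elements in $A$ and $j$ in $B$, lies in exactly those with $i\leq a\leq\ell-j$. So they form a track.

The complex in part~1 is a skeleton of $M_a$. The intersection in part~2 is either that skeleton or $M_a\cap M_{a+1}$, which is a join of two skeleta of simplices and has rank $\ell-1$. All of these are Cohen--Macaulay.
\end{proof}

\begin{thm}\label{t:serre}
Let $r,\ell\geq2$ and $N\geq\max(2\ell,27)$. There is a pure simplicial complex $\Delta$ of rank $d=(r+1)(\ell-1)+2$, on $2(r+1)N$ vertices, with diameter at least
\[
 (\ell-1)\Bigl\lfloor\frac{N}{8\ln N}\Bigr\rfloor-1,
\]
whose face ring over every field satisfies $(S_r)$ and has depth at least $d-2$.
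\end{thm}
\begin{proof}
Take $r+1$ copies $K^0,\ldots,K^r$ of the track in Lemma~\ref{l:ehrr}, on disjoint vertex sets. Move an index vector $(t_0,\ldots,t_r)$ from $(1,\ldots,1)$ to $(T,\ldots,T)$ by increasing its coordinates by $1$, one at a time and in cyclic order. The coordinates always differ by at most $1$. At step $u$, let
\[
 Y_u=K^0_{t_0}*\cdots*K^r_{t_r},
\]
and let $L_u$ consist of the faces of $Y_u$ with at most $d$ vertices. Since $Y_u$ is pure of rank $(r+1)\ell\geq d$, the complex $L_u$ is pure of rank $d$. The $L_u$ form a convex sequence, because each $t_i$ is nondecreasing. Let $\Delta$ be their union.

\emph{The diameter.} Write a face $\sigma$ of $\Delta$ as $\sigma_0\cup\cdots\cup\sigma_r$, according to the copies. If $|\sigma|\geq d-1$, then $|\sigma_i|=\ell$ for some $i$. Such a component $\sigma_i$ is a facet of a unique $K^i_t$; call $t$ its time. For a facet $F$ of $\Delta$, let $\tau(F)$ be the least time of a component of size $\ell$. All such components of $F$ have time $\tau(F)$ or $\tau(F)+1$. Adjacent facets share a component of size $\ell$, so their values of $\tau$ differ by at most $1$. As $\tau$ takes the values $1$ and $T$, the diameter is at least $T-1$.

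\emph{The links.} Fix $\sigma\in\Delta$, and put $e=d-|\sigma|$ and $j_i=\ell-|\sigma_i|$. Then $\sum_ij_i=e+r-1$. Let $b_i=j_i$ if $j_i\leq1$, and $b_i=j_i-1$ otherwise. Purity and Lemma~\ref{l:ehrr} give
\[
 \delta_{K^i_t}(\sigma_i)\geq b_i
 \qquad\text{and}\qquad
 \delta_{K^i_t\cap K^i_{t+1}}(\sigma_i)\geq j_i-1\geq b_i-1
\]
for all $t$. The function $\delta$ is additive under joins, by the K\"unneth formula, and $Y_u\cap Y_{u+1}$ differs from $Y_u$ in one factor only. With $b=\sum_ib_i$, it follows that $\delta_{Y_u}(\sigma)\geq b$ and $\delta_{Y_u\cap Y_{u+1}}(\sigma)\geq b-1$. Discarding the faces with more than $d$ vertices does not change the homology of the link of $\sigma$ in degrees below $e-1$. Hence
\[
 \delta_{L_u}(\sigma)\geq\min(e,b)\qquad\text{and}\qquad
 \delta_{L_u\cap L_{u+1}}(\sigma)\geq\min(e,b-1).
\]
Lemma~\ref{l:local} now gives $\delta_\Delta(\sigma)\geq\min(e,b)$.

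Let $g$ be the number of indices with $j_i\geq2$, so that $b=e+r-1-g$. If $g\leq r-1$, then $b\geq e$. If $g\geq r$, then $b\geq g\geq r$, since $b_i\geq1$ for each of those indices. This proves \eqref{eq:serre}. Finally $g\leq r+1$ gives $b\geq e-2$, which is the bound on the depth.
\end{proof}

\begin{cor}
For fixed $r\geq2$ there are $(S_r)$ complexes with at most $n$ vertices and diameter at least
\[
 (1-o(1))\,\frac{n^2}{64(r+1)^2\ln n}.
\]
In particular, normal complexes can have diameter $\Omega(n^2/\log n)$.
\end{cor}
\begin{proof}
Take $\ell=\lfloor n/(4r+4)\rfloor$ and $N=2\ell$ in Theorem~\ref{t:serre}.
\end{proof}

\section{Remarks and open problems}

Our results do not decide the linear Hirsch problem for polytopes or for spheres. The complexes in Theorem~\ref{t:main} are not pseudomanifolds: already in $X_4(I)$, with $|I|=4$, each triangle lies in four facets. Extending the construction to spheres would require a substitute for these sum complexes, and we do not know of one.

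H\"ahnle conjectured that connected layer families of rank $d$ on $n$ vertices have diameter at most $d(n-1)$; see \cite{San13}. That bound would apply to all normal complexes. If it holds, then Theorem~\ref{t:serre} is sharp for fixed $r$, up to a logarithmic factor.

The true order of growth for Cohen--Macaulay complexes remains open. There is a simple reason why the track of Lemma~\ref{l:ehrr} does not adapt to that case. Suppose a Cohen--Macaulay complex of rank $\ell$ contains all $(\ell-1)$-subsets of its $N$ vertices. Its top boundary map must be onto the cycles of that skeleton, so it has at least $\binom{N-1}{\ell-1}$ facets. At most $N/\ell$ such complexes can be pairwise facet-disjoint, compared with about $N/\log N$ when only a covering is required. This limits the method and is not an upper bound on diameters. It does suggest asking whether the later terms of a linear irreducible resolution force the diameter to be $O(n\log n)$.

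\end{document}
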